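\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\dd}{{\rm d}}
\newcommand{\re}{{\rm e}}
\newcommand{\ep}{\epsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\1}{{\bf 1}}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{center}
{\Large\sc Soliton positions and the kinetic equation\\[1mm] of the KdV soliton gas at every density}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

Doyon assigned a position to each soliton of a Korteweg--de Vries (KdV) multi-soliton field, and showed that these positions reproduce the conserved densities if the spectral parameters are regular and the gas is away from condensation. We remove both hypotheses and find the optimal error. For any $N$ solitons of bounded amplitude, the charge of the field in an interval and that of the solitons positioned there differ by $O(\min\{\sqrt N,\log(2/\Delta)\})$, where $\Delta$ is the smallest spectral gap. We then derive El's kinetic equation. For any sequence of multi-soliton solutions of bounded amplitude, large-scale convergence of the initial density of states implies convergence at all times to a weak solution of that equation. This solution exists and is unique for every attainable initial density, condensates included. Neither randomness nor low density is assumed.

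\tableofcontents

\section{Introduction}

{\em KdV solitons---} An $N$-soliton solution of the KdV equation
\begin{equation}
\p_tu+6u\p_xu+\p_x^3u=0
\end{equation}
is specified by distinct spectral parameters $\chi_i>0$ and impact parameters $y_i\in\R$. An isolated soliton moves at velocity $4\chi_i^2$. A collision with soliton $j$ displaces it by a distance $g(\chi_i,\chi_j)/\chi_i$, where
\begin{equation}
g(z,\chi)=\log\Big|\frac{z+\chi}{z-\chi}\Big|.
\end{equation}
Extending Zakharov's theory of dilute gases \cite{Z}, El \cite{El} predicted that the large-scale density of states $\rho_{x,t}(\dd\chi)$ of a dense gas obeys
\begin{gather}
\p_t\rho+\p_x(v\rho)=0,\label{cont}\\
v(\chi)=4\chi^2+\frac1\chi\int g(\chi,\chi')\big(v(\chi)-v(\chi')\big)\,\rho(\dd\chi').\label{eos}
\end{gather}
This is the generalised hydrodynamics (GHD) of KdV.

\medskip\noindent
{\em Quasiparticles---} Doyon \cite{D} constructed soliton positions $x_i$, the {\em KdV rods}, by a finite algorithm. He proved that, on large scales, the $k$th conserved density of $u$ is obtained by putting the charge $\chi_i^{2k+1}$ at each $x_i$ \cite[Thms 2.4, 2.5]{D}. The $\chi_i$ must stay away from $0$ and not be too close to each other, and the rods must leave a fraction of space free. The last condition excludes condensates. It is verified in \cite{D} for gases of vanishing density. Its persistence in time, and the derivation of \eqref{cont}, \eqref{eos}, are left open there.

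\medskip\noindent
{\em Results---} We assume only that the $\chi_i$ are bounded above.
\begin{itemize}
\item The rods describe the conserved densities in every configuration, hence at every time, with an error of optimal order (Theorems \ref{theoloc} and \ref{theosharp}).
\item The kinetic equation has a unique global weak solution for every admissible initial density (Theorem \ref{theowp}).
\item This solution is the large-scale limit of the multi-soliton dynamics, both for the conserved densities and for the rods (Theorem \ref{theohydro}).
\end{itemize}
This completes the three-step programme set out in the Conclusion of \cite{D}. The proofs in \cite{D} pass through a pointwise statement: deleting the rods outside a cell hardly changes the field inside it. We show that this statement is false without a density condition (Proposition \ref{propcrit}). We work instead with the Jost function at complex spectral parameter.

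\medskip\noindent
{\em Literature remarks---} Hydrodynamic limits are known for hard rods \cite{BDS} and the box-ball system \cite{CS}. The closest result is that of Aggarwal and Nicoletti \cite{AN}, who derive GHD for the Toda lattice with independent random initial data at small positive density, by propagating eigenvector localisation in time. For KdV, Lax and Levermore \cite{LL} characterised the weak limits of semiclassical multi-soliton ensembles by a variational problem. Condensates are related to the Whitham equations in \cite{CERT}, and the integral equations behind \eqref{eos} are studied by potential theory in \cite{KT}. The analogue of \eqref{eos} for a trial soliton crossing a particular modified-KdV gas is proved in \cite{GGJMM}. Bonnemain, Copie, Suret and Randoux \cite{BCSR} study the density of states built from squared eigenfunctions, which we also use; they leave the derivation of the kinetic equation open. H\"ubner and Doyon \cite{HD} prove well-posedness of GHD under a bound on the occupation function, a quantity which is infinite in a condensate.

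Several of our tools have earlier sources. The rod algorithm is a weighted Leja construction, and Lemma \ref{lemover} adapts the averaging argument of Andrievskii and Nazarov for real Leja points \cite{AnNa}. Bounds on reflectionless potentials that are uniform in $N$ go back to Lundina \cite{Lu}. Lemma \ref{lemthou} is a finite-volume form of the Thouless formula, cf.\ \cite{JM}, and the use of subharmonicity in that context is due to Craig and Simon \cite{CrS}. The uniqueness proof combines the change of coordinates of \cite{DSY} with renormalisation in the sense of \cite{DL}.

\medskip\noindent
{\em Organisation of the paper---} Section \ref{secstate} states the results, Section \ref{sectools} collects the basic lemmas, and Section \ref{secproofs} contains the longer proofs. Section \ref{secconc} lists what remains open.

\medskip\noindent
{\em Notation---} Using the symmetry $u\mapsto c^2u(cx,c^3t)$, we take $0<\chi_i\le1$ throughout. We write $g_{ij}=g(\chi_i,\chi_j)$ for $i\neq j$, $g_{ii}=0$, and
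\begin{equation}
\Delta=\min_{i\ne j}|\chi_i-\chi_j|,\qquad \E=\min\{\sqrt N,\log(2/\Delta)\},
\end{equation}
with $\Delta=1$ if $N=1$. For a measure $\sigma$ on $(0,1]$, we set $\sigma(\phi)=\int\phi\,\dd\sigma$ and $G\sigma(z)=\int g(z,\chi)\sigma(\dd\chi)$. Weak convergence of such measures is tested on $C[0,1]$. Convergence of measures on $(0,1]\times\R$ is tested on compactly supported continuous functions, unless stated otherwise. Constants $c,C,C_k>0$ never depend on $N$, $\chi_i$ or $y_i$.

\section{Statement of the problem and main results}\label{secstate}

\subsection{Background: multi-soliton solutions, conserved densities and rods}

Set $a_i=y_i-\frac1{2\chi_i}\sum_jg_{ij}$ and $b_i=y_i+\frac1{2\chi_i}\sum_jg_{ij}$; these are $X_i^-$ and $X_i^+$ in \cite{D}. The $N$-soliton solution is $u=2\p_x^2\log\tau$, with
\begin{equation}\label{tau}
\tau=\sum_{r\subseteq\{1,\dots,N\}}\tau_r,\qquad
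\tau_r=\exp\Big[2\sum_{i\in r}\chi_i(x-a_i-4\chi_i^2t)-\sum_{i,j\in r}g_{ij}\Big].
\end{equation}
We use the following classical facts \cite{GGKM,BBT}. The Jost function
\begin{equation}\label{jost}
\psi(x,t,z)=\re^{zx-4z^3t}m(x,t,z),\qquad m=\sum_r\frac{\tau_r}\tau B_r(z),\qquad B_r(z)=\prod_{i\in r}\frac{z-\chi_i}{z+\chi_i}
\end{equation}
solves
\begin{equation}\label{lax}
\psi_{xx}+u\psi=z^2\psi,\qquad \psi_t=u_x\psi-(2u+4z^2)\psi_x,
\end{equation}
and $\psi_i=\sqrt{2\chi_i}\,\re^{-\chi_ia_i}\psi(x,t,\chi_i)$ are the normalised bound states. The function $w=\psi_x/\psi$ satisfies $w_x+w^2=z^2-u$. Hence $w=z+\sum_{n\ge1}w_nz^{-n}$ at infinity, where each $w_n$ is a polynomial in $u,u_x,\dots$. The conserved densities are $\mathtt P_k[u]=-(k+\frac12)w_{2k+1}$, so that $\mathtt P_0=u/4$. Other conventions differ by total derivatives, which affect none of our statements, by Lemma \ref{lembound}.

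The rods at time $0$ are placed one at a time \cite[Sec.~2.3]{D}. Each soliton not yet placed has the tentative position $a_i+\chi_i^{-1}\sum_{j\text{ placed}}g_{ij}$. The one with the smallest tentative position is placed there, ties going to the smallest $\chi_i$. The successive positions increase strictly, and
\begin{equation}\label{rods}
\chi_i(x_i-a_i)=\sum_{j:x_j<x_i}g_{ij},\qquad
\chi_i(x_i-x_k)\ge\sum_{j:x_k\le x_j<x_i}g_{ij}\quad(x_k<x_i).
\end{equation}
The positions $x_i(t)$ are obtained from $y_i+4\chi_i^2t$. Statements valid for all impact parameters may therefore be written at $t=0$.

\subsection{How the rods relate to the field}

\begin{theorem}[Locality of the charges]\label{theoloc}
For each $k\ge0$ there is $C_k$ such that, for all $N$, all distinct $\chi_i\in(0,1]$, all $y_i\in\R$ and all $x\in\R$,
\begin{equation}\label{loc}
\Big|\int_{-\infty}^x\mathtt P_k[u]-\sum_{i:x_i\le x}\chi_i^{2k+1}\Big|\le C_k\E .
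\end{equation}
\end{theorem}

Thus the average of $\mathtt P_k[u]$ on any cell of length $L$ is given by the rods up to $2C_k\E/L$. Integration by parts gives, for Schwartz $f$,
\begin{equation}\label{weak}
\Big|\int f(x)\,\mathtt P_k[u](Lx)\,\dd x-\frac1L\sum_if(x_i/L)\chi_i^{2k+1}\Big|\le \frac{C_k\E}L\|f'\|_{L^1}.
\end{equation}
The error vanishes for all $L\gg\sqrt N$, and in particular at the Euler scale $L=N$. Regular spectral parameters in the sense of \cite{D} have $\E=N^{o(1)}$. For these we recover the statements of \cite[Thms 2.4, 2.5]{D} on conserved densities, at every scale $L=N^\lambda$ with $\lambda>0$, without the density condition. If $\bar\chi=\max_i\chi_i$ is arbitrary, scaling turns the bound in \eqref{loc} into $C_k\bar\chi^{2k+1}\min\{\sqrt N,\log(2\bar\chi/\Delta)\}$.

\begin{theorem}[Optimality]\label{theosharp}
For each $k\ge0$ there are $c,n_0>0$ with the following property. Suppose that $0<\delta\le1/(4N)$ and $n:=\lfloor\min\{\sqrt N,\log_4(1/\delta)\}\rfloor\ge n_0$. Then there are an $N$-soliton field with $\Delta\ge\delta$, and an interval $I$ of length at most $n/c$ containing no rod, such that $\int_I\mathtt P_k[u]\ge cn$.
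\end{theorem}

For $I=[I_-,I_+]$, the fluid-cell projection $\mathcal F_Iu$ of \cite{D} keeps the solitons with $x_i\in I$, and replaces $a_i$ by $a_i+\chi_i^{-1}\sum_{j:x_j<I_-}g_{ij}$. Its rods are those of $u$ that lie in $I$. The quasiparticle criterion of \cite{D} asks that $\mathcal F_Iu$ be small outside $I$ and close to $u$ inside. Only the first half holds without a density condition.

\begin{prop}[The two halves of the criterion]\label{propcrit}
(i) For every multi-soliton field, every $I$ and every $x\notin I$,
\begin{equation}\label{supp}
0\le\mathcal F_Iu(x)\le8(2/\Delta)^{400}\sum_{i:x_i\in I}\chi_i^2\,\re^{-2\chi_i\dist(x,I)}.
\end{equation}
(ii) Let $\chi_i=\frac12+\frac i{2N}$ and $I=[0,L]$, where $L=N^\lambda$ and $0<\lambda<1/4$. There are $\ep>0$ and a sequence of impact parameters such that $\sup_{[\ep L,L/2]}|u-\mathcal F_Iu|$ does not tend to $0$.
\end{prop}

\subsection{The kinetic equation}

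Let $\A$ be the set of positive measures $\lambda$ on $(0,1]$ such that $G\lambda(\chi)\le\chi$ for all $\chi>0$. This says that the ``density of space'' $1-G\lambda(\chi)/\chi$ is non-negative. Condensates are the case of equality on the support. A {\em profile} is a measure $\rho_x(\dd\chi)\dd x$, where $x\mapsto\rho_x\in\A$ is Borel.

\begin{defi}[Weak solutions]\label{defsol}
A {\em flow} is a Borel family $\rho_{x,t}\in\A$, $(x,t)\in\R^2$, together with a bounded Borel function $v(\chi,x,t)$, such that the profile $\rho_t=\rho_{x,t}(\dd\chi)\dd x$ is continuous in $t$, and
\[
\p_t\,\rho_{x,t}(\phi)+\p_x\,\rho_{x,t}(v\phi)=0
\]
in distributions for every $\phi\in C[0,1]$. It is a {\em weak solution} if \eqref{eos} holds almost everywhere for $\rho_{x,t}(\dd\chi)\dd x\dd t$.
\end{defi}

\begin{theorem}[Existence and uniqueness]\label{theowp}
Every profile is the value at $t=0$ of a weak solution with $|v|\le12$. Any two weak solutions with the same initial profile have the same $\rho_t$ for all $t\in\R$.
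\end{theorem}

A multi-soliton solution has two natural densities of states at scale $L$, built from the bound states and from the rods:
\begin{equation}
\rho^L_t=\sum_i\delta_{\chi_i}(\dd\chi)\,\psi_i(Lx,Lt)^2\,\dd x,\qquad
\rho^{L,\rm emp}_t=\frac1L\sum_i\delta_{(\chi_i,\,x_i(Lt)/L)}.
\end{equation}

\begin{theorem}[Hydrodynamic limit]\label{theohydro}
Take any sequence of multi-soliton solutions with spectral parameters in $(0,1]$, and any sequence $L\to\infty$.
\begin{itemize}
\item[(i)] Every subsequence has a further subsequence along which $\rho_0^L$ converges to a profile. Conversely, every profile is the limit of $\rho^L_0$ for some sequence with $\E=o(L)$.
\item[(ii)] Suppose that $\rho^L_0\to\rho_0$, and let $\rho$ be the weak solution starting from $\rho_0$. Then $\rho_t^L\to\rho_t$ for every $t\in\R$, and for all $k\ge0$ and $f\in L^1(\R)$,
\begin{equation}\label{hydro}
\int f(x)\,\mathtt P_k[u](Lx,Lt)\,\dd x\longrightarrow\iint f(x)\,\chi^{2k+1}\rho_{x,t}(\dd\chi)\,\dd x.
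\end{equation}
\item[(iii)] If $\E=o(L)$, which is automatic for $L=N$, then $\rho_t^{L,\rm emp}-\rho^L_t\to0$ for every $t$.
\end{itemize}
\end{theorem}

Part (ii) requires no relation between $N$ and $L$.

\subsection{Explicit example: dense random gases}

The following covers the homogeneous gas discussed heuristically in \cite[Sec.~5.3]{D}, at any density.

\begin{prop}\label{proprand}
Let $\nu$ be a measure of total mass $|\nu|\in(0,\infty)$ on $(0,1]\times\R$, whose spectral marginal $\bar\nu$ has a bounded density. Let $L=N/|\nu|$, and let the pairs $(\chi_i,y_i/L)$ be independent with law $\nu/|\nu|$. Almost surely $\E=o(L)$, and for all $(x,t)$ the measure $L^{-1}\sum_{i:x_i(Lt)\le Lx}\delta_{\chi_i}$ converges weakly. Its limit is the unique $\mu$ that is the spectral marginal of a measure $\theta\nu$ with
\begin{equation}\label{fixed}
\1_{y<Y(\chi)}\le\theta(\chi,y)\le\1_{y\le Y(\chi)},\qquad Y(\chi)=x-4\chi^2t+\frac1\chi G\big(\tfrac12\bar\nu-\mu\big)(\chi).
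\end{equation}
In particular, parts (ii) and (iii) of Theorem \ref{theohydro} apply.
\end{prop}

Eq.~\eqref{fixed} is a variational condition of the type found in \cite{LL}, and a form of the fixed-point equations of \cite{DSY,HD}.

\section{Jost functions, rods and energy}\label{sectools}

\subsection{Estimates uniform in the number of solitons}

For $i\notin r$ we have, at $t=0$,
\begin{equation}\label{add}
\tau_{r\cup\{i\}}=\re^{2\chi_i(x-a_i)}B_r(\chi_i)^2\,\tau_r .
\end{equation}
Inserting this in \eqref{jost} gives
\begin{equation}\label{res}
\operatorname*{Res}_{z=-\chi_i}m=-2\chi_i\re^{2\chi_i(x-a_i)}m(\chi_i)=-\sqrt{2\chi_i}\,\re^{\chi_i(x-a_i)}\psi_i .
\end{equation}
At time $t$, replace $a_i$ by $a_i+4\chi_i^2t$. Hence, for any space-time points $p,q$, the function $\psi(p,z)\psi(q,-z)$ is holomorphic in $\Re z>0$ except for simple poles at the $\chi_i$, with
\begin{equation}\label{res2}
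\operatorname*{Res}_{z=\chi_i}\ \psi(p,z)\psi(q,-z)=\psi_i(p)\psi_i(q).
\end{equation}
Let $D(z)=m(z)m(-z)$, and let $\Omega$ be the Riemann sphere with $[-1,1]$ removed. The Wronskian of $\psi(\pm z)$, evaluated as $x\to-\infty$, gives
\begin{equation}\label{wron}
Dw=z+\tfrac12D_x .
\end{equation}

\begin{lemma}[Uniform bounds]\label{lembound}
We have
\begin{equation}\label{D}
D=1+\sum_i\frac{2\chi_i\psi_i^2}{z^2-\chi_i^2},\qquad\sum_i\frac{\psi_i^2}{\chi_i}\le\frac12,\qquad u=4\sum_i\chi_i\psi_i^2\in[0,2].
\end{equation}
Also $\sum_i(\p_x^n\psi_i)^2/\chi_i\le C_n$ and $|\p_x^nu|\le C_n$. The functions $D$, $1/D$ and $w-z$ are holomorphic on $\Omega$, and are bounded on each compact subset by a constant depending only on that subset.
\end{lemma}
\begin{proof}
The function $D$ is even, rational and equal to $1$ at infinity, so \eqref{res2} gives the first formula. The second is $D(0)=m(0)^2\ge0$. The third follows from the order $1/z$ of \eqref{wron}, since $w_1=-u/2$.

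The vector $\Psi=(\psi_i/\sqrt{\chi_i})_i$ is bounded in $\ell^2$. By \eqref{lax} so is $\Psi_{xx}$, and by Taylor's formula so is $\Psi_x$. Bounds on the first $n$ derivatives of $\Psi$ give bounds on those of $u$, and then on $\p_x^{n+2}\Psi$. This proves the derivative bounds by induction.

By \eqref{D},
\begin{equation}\label{kappa}
D=\int\frac{z^2}{z^2-s}\,\kappa(\dd s)
\end{equation}
for a probability measure $\kappa$ on $\{0,\chi_1^2,\dots,\chi_N^2\}$. Let $d=\dist(z^2,[0,1])$. By convexity there is a unimodular $\omega$ with $\Re(\bar\omega(z^2-s))\ge d$ on $[0,1]$. Hence $|z|^2d/(|z|^2+1)^2\le|D|\le|z|^2/d$. The claim on $w$ follows from \eqref{wron}.
\end{proof}

In particular $m$ has no zero in $\Omega$. Logarithms on $\Omega$ are normalised to vanish at infinity. Set $K_i(x,t)=\int_{-\infty}^x\psi_i(x',t)^2\dd x'$.

\begin{lemma}[Thouless formula with bounded error]\label{lemthou}
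On compact subsets of $\Omega$, uniformly in all other parameters,
\begin{equation}\label{thou}
\log m=\sum_iK_i\log\frac{z-\chi_i}{z+\chi_i}+O(1).
\end{equation}
Moreover
\begin{gather}
\Big|\int_{-\infty}^x\mathtt P_k[u]-\sum_i\chi_i^{2k+1}K_i\Big|\le C_k,\label{PK}\\
\p_tK_i=-(12\chi_i^2-6u)\psi_i^2+2\p_x^2(\psi_i^2).\label{Kt}
\end{gather}
\end{lemma}
\begin{proof}
Differentiating the Riccati equation in $z$ gives $\p_xw_z=2z-2ww_z$. With \eqref{wron}, this becomes $\p_x(Dw_z)=2z(D-w_z)$. As $\p_x\p_z\log m=w_z-1$, integration from $x=-\infty$ yields
\[
\p_z\log m=\sum_iK_i\frac{2\chi_i}{z^2-\chi_i^2}-\frac{Dw_z-1}{2z}.
\]
By Lemma \ref{lembound} the last term is locally uniformly bounded, and it is $O(z^{-3})$ at infinity. Integrating in $z$ proves \eqref{thou}. Cauchy's estimate for the coefficient of $z^{-2k-1}$ gives \eqref{PK}.

By \eqref{lax}, $\phi=\psi_i^2$ satisfies $\phi_t=2u_x\phi-(4\chi_i^2+2u)\phi_x$ and $\phi_{xxx}=4(\chi_i^2-u)\phi_x-2u_x\phi$. These combine into the $x$-derivative of \eqref{Kt}.
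\end{proof}

\subsection{An approximate exclusion rule on the other side}

Define
\begin{equation}
h_i(x)=\chi_i(x-a_i)-\sum_{j:x_j\le x}g_{ij}.
\end{equation}
Let $S_i$ be the number of dyadic intervals $[2^{-s},2^{1-s})$ containing one of the distances $|\chi_j-\chi_i|$, $j\ne i$. Note that $S_i\le\log_2(2/\Delta)$.

\begin{lemma}[Two-sided exclusion]\label{lemover}
If $x<x_i$ then $h_i(x)\le0$. If $x\ge x_i$ then $h_i(x)\ge-134\,S_i$.
\end{lemma}

The first statement is built into the algorithm: once the rods in $(-\infty,x]$ are placed, every remaining tentative position exceeds $x$. The second bounds the ``dark space'' of \cite{D} in every configuration. It is proved in Section \ref{ssecover}.

\subsection{The energy and the potential of a flow}

Letting $\chi\to0$ in $G\lambda(\chi)/\chi\le1$, Fatou's lemma gives $\int\chi^{-1}\dd\lambda\le1/2$ on $\A$. With the lower semicontinuity of $g$, this shows that the convex set $\A$ is weakly compact. For $\Re z>0$ we have $0\le g(z,\chi)\le g(\Re z,\chi)$, so $0\le G\lambda(z)\le\Re z$ for $\lambda\in\A$.

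In the variable $s=\log(\chi/\chi')$, the kernel $g$ is $\log\coth(|s|/2)$, whose Fourier transform is $(\pi/k)\tanh(\pi k/2)$. For finite signed measures with $\int G|\sigma|\,\dd|\sigma|<\infty$, it follows that
\begin{equation}\label{energy}
\|\sigma\|^2:=\int G\sigma\,\dd\sigma=\int_\R\frac{\tanh(\pi k/2)}{2k}\,\big|\sigma(\chi^{{\rm i}k})\big|^2\dd k .
\end{equation}
(The kernel is convex for $s>0$, hence a positive mixture of triangular kernels. For each of these the identity is Fubini's theorem.) So $\|\cdot\|$ is a norm, and these measures embed isometrically in a weighted $L^2$ space $\mathcal H$. We need two consequences.
\begin{itemize}
\item[(E1)] If $\lambda\in\A$, then $\int|G\sigma|\,\dd\lambda\le\|\sigma\|$. Indeed, as $g\ge0$, the measure ${\rm sgn}(G\sigma)\lambda$ has norm at most $\|\lambda\|\le1$.
\item[(E2)] If $|\sigma_n|\in C\A$ and $\sigma_n\to\sigma$ weakly, then $\sigma_n\to\sigma$ weakly in $\mathcal H$. Indeed, the sequence is bounded in $\mathcal H$, and the transforms converge pointwise because no mass escapes to $\chi=0$.
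\end{itemize}

\begin{lemma}[Potential]\label{lempot}
Let $(\rho,v)$ be a flow with $|v|\le V$, and write $\jmath=v\rho$. There are signed measures $\mu_p$, $p\in\R^2$, with $\mu_{0,0}=0$, such that $p\mapsto\mu_p(\phi)$ is Lipschitz with gradient $(\rho_p(\phi),-\jmath_p(\phi))$ for every bounded Borel $\phi$. For all $t,x,x',p,q$,
\begin{equation}\label{pot}
\mu_{x',t}-\mu_{x,t}=\int_x^{x'}\rho_{s,t}\,\dd s,\qquad|\mu_p-\mu_q|\in C_V|p-q|\,\A .
\end{equation}
For almost every $p$ and every $e\in\R^2$, the quotient $(\mu_{p+\ep e}-\mu_p)/\ep$ tends to $e_1\rho_p-e_2\jmath_p$ as $\ep\to0$, both weakly and in the norm of $\mathcal H$.
\end{lemma}
\begin{proof}
For continuous $\phi$, the stated gradient is bounded and curl-free. This defines $\mu_p(\phi)$, which is a bounded linear functional of $\phi$. The gradient identity extends to Borel $\phi$ by the monotone class theorem. The first relation in \eqref{pot} holds for almost every $t$, hence for all $t$ by continuity. The second follows from it, because $|v|\le V$ gives $\mu_{x-V|s|,t}\le\mu_{x,t+s}\le\mu_{x+V|s|,t}$.

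Thus $p\mapsto\mu_p$ is Lipschitz into $\mathcal H$, and so differentiable almost everywhere. Rademacher's theorem for a countable dense set of $\phi$ identifies the weak limit of the quotients. By (E2) the two limits agree.
\end{proof}

\section{Proofs}\label{secproofs}

\subsection{Two-sided exclusion}\label{ssecover}

We prove the second statement of Lemma \ref{lemover}. Label the rods in $[x_i,x]$ by $0,1,\dots,n$ from left to right, and write $\xi=\chi_0$. We may assume $n\ge1$. By \eqref{rods}, it suffices to show
\begin{equation}\label{goal}
\sum_{k=1}^ng(\xi,\chi_k)\le\xi(x_n-x_0)+134\,S_i .
\end{equation}
For $0\le k\le n$, let $\xi_k^-<\xi<\xi_k^+$ be the two neighbours of $\xi$ in $\{0,\infty,\chi_{k+1},\dots,\chi_n\}$. Let $\pi_k$ be the probability measure on $\{\xi_k^-,\xi_k^+\}$ with mean $\xi$; if $\xi_k^+=\infty$, put all its mass at $\xi_k^-$. With $g(0,\cdot)=g(\infty,\cdot)=0$, define
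\[
A_k(\chi)=\int g(\omega,\chi)\,\pi_k(\dd\omega),\qquad \Phi_k=\max_\pm g(\xi_k^\pm,\xi),\qquad e_k=g(\xi,\chi_k)-A_k(\chi_k)\quad(k\ge1).
\]
Then $A_n=0$, $\Phi_n=0$ and $\Phi_{k-1}=\max\{\Phi_k,g(\xi,\chi_k)\}$.

\medskip\noindent
{\em Averaging the exclusion inequalities.} Fix $l\ge1$. The weight $\pi_k(\{\chi_l\})$ is non-decreasing in $k\in\{0,\dots,l-1\}$, since deleting other points can only increase it. It is therefore a non-negative combination of the sequences $\1_{k\ge k_0}$, and the inequalities in \eqref{rods} give
\[
\sum_{k<l}\pi_k(\{\chi_l\})\big[\chi_l(x_{k+1}-x_k)-g_{lk}\big]\ge0 .
\]
Sum over $l$. As $\pi_k$ has mean at most $\xi$, we get $\xi(x_n-x_0)\ge\sum_{k=0}^nA_k(\chi_k)$. So \eqref{goal} will follow from
\begin{equation}\label{goal2}
\sum_{k=1}^ne_k-A_0(\xi)\le134\,S_i .
\end{equation}

\medskip\noindent
{\em A general bound on $e_k$.} We claim that
\begin{equation}\label{APhi}
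A_k(\xi)\ge\Phi_k-2 .
\end{equation}
This is clear if $\xi_k^+=\infty$. Otherwise put $a=\xi-\xi_k^-\le\xi$ and $b=\xi_k^+-\xi$. Depending on which neighbour attains the maximum, $\Phi_k-A_k(\xi)$ is
\[
\frac b{a+b}\log\frac{a(2\xi+b)}{b(2\xi-a)}\le\frac b{a+b}\log\Big(1+\frac{2a}b\Big)\le2,
\quad\text{or}\quad
\frac a{a+b}\log\frac{b(2\xi-a)}{a(2\xi+b)}\le\frac a{a+b}\cdot\frac ba\le1 .
\]
Next, $\re^{-g}$ is the pseudo-hyperbolic metric. Its triangle inequality gives, for $\omega=\xi_k^\pm$,
\begin{align*}
g(\omega,\chi_k)&\ge\min\{g(\omega,\xi),g(\xi,\chi_k)\}-\log2\\
&\ge\min\{\Phi_k,g(\xi,\chi_k)\}-\big(\Phi_k-g(\omega,\xi)\big)-\log2 .
\end{align*}
Averaging over $\pi_k$ and using \eqref{APhi}, we obtain
\begin{equation}\label{ek1}
e_k\le\Phi_{k-1}-\Phi_k+3 .
\end{equation}

\medskip\noindent
{\em Better bounds for most $k$.} Write $\chi=\chi_k$. The function $g(\cdot,\chi)$ is convex on each side of $\chi$, and decreasing to the right of $\chi$. Hence $e_k\le0$ if $\chi\notin(\xi_k^-,\xi_k^+)$. Call the other indices {\em records}. For a record, let $\omega$ be the neighbour $\xi_k^\pm$ on the same side of $\xi$ as $\chi$, and let $\theta_k=|\omega-\chi|/|\chi-\xi|$. We claim that
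\begin{equation}\label{ek2}
e_k\le21\,\theta_k\qquad\text{if }\theta_k\le1 .
\end{equation}
Let $T$ be the tangent line to $g(\cdot,\chi)$ at $\xi$. It lies below $g(\cdot,\chi)$ at the other neighbour, and $g(\xi,\chi)\le\int T\,\dd\pi_k$. So $e_k\le\max\{0,T(\omega)-g(\omega,\chi)\}$. With $s=2\chi/(\xi+\chi)<2$, we have $T(\omega)=g(\xi,\chi)+(1+\theta_k)s$.

If $\chi>\xi$, then $T(\omega)-g(\omega,\chi)\le\log\theta_k+4\le\re^3\theta_k$. If $\chi<\xi$, then $s<1$ and $\re^{g(\xi,\chi)}=1/(1-s)$, so that
\[
T(\omega)-g(\omega,\chi)\le\re^{-g(\omega,\chi)}\big(\re^{T(\omega)}-1\big)\le\frac{\chi-\omega}\chi\cdot\frac{\re^{2s}-1+s}{1-s}\le\frac{\chi-\omega}\chi\cdot\frac{\re^2s}{1-s}=2\re^2\theta_k .
\]
This proves \eqref{ek2}.

\medskip\noindent
{\em Summation.} Consider the records on one side of $\xi$ for which $|\chi_k-\xi|$ lies in a given dyadic interval $[d,2d)$. The open intervals between $\chi_k$ and its neighbour $\omega$ are pairwise disjoint. Those with $\theta_k>1$ contain the point at distance $2d$ from $\xi$, so there is at most one. Those with $\theta_k\le1$ lie at distances between $d$ and $4d$ from $\xi$, so their $\theta_k$ sum to at most $3$. There are at most $2S_i$ such groups of records. By \eqref{ek1} and \eqref{ek2}, $\sum_ke_k\le\Phi_0+2S_i(3+63)$. With \eqref{APhi} and $S_i\ge1$, this gives \eqref{goal2}. \qed

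\subsection{Locality of the charges}

We prove Theorem \ref{theoloc} by comparing $m$ with the single term $B_r$ of \eqref{jost} selected by the rods. The ratio may have large residues, which we first damp.

\begin{lemma}\label{lemZ}
There is a finite product $Z(z)=\prod_\zeta\frac{z-\zeta}{z+\zeta}$, with zeros $\zeta\in(0,1]$ counted with multiplicity, such that $\sum_\zeta\zeta\le C\E$ and $|Z(\chi_i)|\le\re^{-134S_i}/N$ for all $i$.
\end{lemma}
\begin{proof}
We need $\sum_\zeta g(\chi_i,\zeta)\ge134S_i+\log N$. If $\chi_i\in(2^{-s-1},2^{-s}]$, then $g(\chi_i,2^{-s})\ge\log3>1$. Below, $s$ runs over the finitely many values that occur.

First give each $2^{-s}$ multiplicity $\lceil C\log(2/\Delta)\rceil$. This suffices because $N\le2/\Delta$ and $S_i\le\log_2(2/\Delta)$. The zeros sum to $O(\log(2/\Delta))$.

Alternatively, let $M=\lceil\sqrt N\rceil$. Let $Q$ consist of every $M$th spectral parameter in increasing order, starting with the smallest, together with the largest. Then $|Q|\le M+1$. For $\chi_i\notin Q$, let $\zeta$ be a nearest point of $Q$. Fewer than $M$ spectral parameters are closer to $\chi_i$ than $\zeta$ is. Hence
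\[
S_i\le M+1+\log_2\frac1{|\chi_i-\zeta|}\le M+s+2+\frac{g(\chi_i,\zeta)}{\log2}.
\]
So it suffices to give multiplicity $200$ to each point of $Q$, and $\lceil C(M+s)\rceil$ to each $2^{-s}$. The zeros now sum to $O(\sqrt N)$.
\end{proof}

\noindent{\em Proof of Theorem \ref{theoloc}.} Let $r=\{i:x_i\le x\}$ and $R=m/B_r$. This rational function has no zero or pole in $\Omega$, and $R(\infty)=1$. By \eqref{jost}, $|R|\le1$ on the imaginary axis. Its poles are simple, and lie among the $\chi_i$ with $i\in r$ and the $-\chi_i$ with $i\notin r$. By \eqref{res}, the residues there have moduli
\[
\sqrt{2\chi_i}\,|\psi_i|\,\re^{-h_i(x)}\quad(i\in r),\qquad\sqrt{2\chi_i}\,|\psi_i|\,\re^{h_i(x)}\quad(i\notin r).
\]
By \eqref{D} and Lemma \ref{lemover}, both are at most $\chi_i\re^{134S_i}$.

In $\Re z\ge0$, each of the two functions $Z(z)R(\pm z)$ therefore has poles only at the $\chi_i$, with residues of modulus at most $\chi_i/N$. The sum of the principal parts is at most $1$ in modulus, both on the imaginary axis and on $|z|=2$. Subtracting it and applying the maximum principle gives $|Z(z)R(\pm z)|\le3$ on the half-circle $|z|=2$, $\Re z\ge0$. There $|Z|\ge\exp(-2\sum\zeta)$. Hence
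\[
\Re\log R\le C\E\qquad\text{on the whole circle }|z|=2 .
\]
As $\log R$ is holomorphic on $\Omega$ and vanishes at infinity, Carath\'eodory's inequality bounds its coefficient of $z^{-n}$ by $2^{n+1}C\E$. For $n=2k+1$, this coefficient is $-2/(2k+1)$ times the difference in \eqref{loc}. \qed

\medskip\noindent{\em Proof of Proposition \ref{propcrit}(i).} Projection does not decrease $\Delta$, so we may assume that all rods lie in $I$. By \eqref{jost}, $|m(\chi_i)|\le1$ and $|\operatorname{Res}_{-\chi_i}m|\le2\chi_i\exp\sum_jg_{ij}$. Thus \eqref{res} gives
\[
\psi_i^2\le2\chi_i\min\big\{\re^{2\chi_i(x-a_i)},\re^{-2\chi_i(x-b_i)}\big\}.
\]
We have $a_i\ge\min_jx_j\ge I_-$, and $\chi_i(I_+-b_i)=h_i(I_+)\ge-134\log_2(2/\Delta)$. Now use $u=4\sum\chi_i\psi_i^2$. \qed

\subsection{Optimality}

We prove Theorem \ref{theosharp}. Let $M=\lfloor\ep n\rfloor$, with $\ep$ a small absolute constant. Take $M$ clusters of $n$ solitons,
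\[
\chi_{\alpha,l}=z_\alpha+(-2)^l4^{-n},\qquad z_\alpha=\frac12+\frac\alpha{4M},\qquad1\le\alpha\le M,\quad1\le l\le n .
\]
For large $n$ these lie in $[1/2,1]$ and are $4^{-n}$-separated. Fix a cluster and omit $\alpha$ from the indices. For $j<l$,
\[
g_{jl}=\Lambda_l-\log\big(1-(-2)^{j-l}\big)+O(2^{-n}),\qquad\Lambda_l=\log(2z_\alpha4^n2^{-l}).
\]
The products $\Pi_d=\prod_{s=1}^d(1-(-2)^{-s})$ lie in $[1,3/2]$, as one sees by pairing consecutive factors, and $\Pi_1=3/2$. Choose numbers $\xi_l$ with $z_\alpha(\xi_l-\xi_{l-1})=\Lambda_l-\frac14$. Set $a_l=\xi_l-\chi_l^{-1}\sum_{j<l}g_{lj}$, the sum being within the cluster. Fix the common shift of the $\xi_l$ by requiring $b_{\alpha,n}=0$.

For $d=l-k\ge1$ and large $n$,
\begin{equation}\label{margin}
z_\alpha\Big(\xi_l-\xi_k-\frac1{\chi_l}\sum_{j=k}^{l-1}g_{lj}\Big)=\binom d2\log2-\frac d4+\log\Pi_d+o(1)\ge\frac1{10}.
\end{equation}
Suppose that the members of the cluster placed so far are $1,\dots,k-1$. The bracket in \eqref{margin} is then the difference between the tentative positions of $l$ and $k$, apart from the contribution of the other clusters. That contribution varies by only $O(n^32^{-n})$ across the cluster. So every cluster is placed in the order $1,\dots,n$. The last rod of all is therefore some $(\alpha,n)$, and it sits at $b_{\alpha,n}=0$. No rod lies to the right of $0$.

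On the other hand,
\[
\chi_{\alpha,1}b_{\alpha,1}=\sum_{l=2}^ng_{1l}-z_\alpha(\xi_n-\xi_1)+o(1)=\frac{n-1}4-\log\Pi_{n-1}+o(1)\ge\frac n4-1 .
\]
Let $r$ be the set of the $M$ solitons $(\alpha,1)$. Then $\sum_{i,j\in r}g_{ij}\le\sum_{\alpha\ne\beta}\log(8M/|\alpha-\beta|)\le CM^2$. Let $\tau_{\rm all}$ be the term of \eqref{tau} containing all solitons. The function $\log(\tau/\tau_{\rm all})$ has second derivative $u/2$ and decays exponentially at $+\infty$. Keeping only the term of $\tau$ indexed by the complement of $r$, we get
\[
\frac12\int_0^\infty xu\,\dd x=\log\frac{\tau(0)}{\tau_{\rm all}(0)}\ge2\sum_{i\in r}\chi_ib_i-\sum_{i,j\in r}g_{ij}\ge cn^2
\]
if $\ep$ is small. By \eqref{supp}, $\int_{Cn}^\infty xu\,\dd x\le1$ for a large $C$. Hence $I=[1,Cn]$ satisfies $\int_Iu\ge c'n$. By \eqref{PK} and \eqref{D}, $\int_I\mathtt P_k[u]\ge4^{-k-1}\int_Iu-2C_k$, which is of order $n$.

Finally, add $N-Mn$ solitons with spectral parameters $j/(4N)$ and send their $a_j$ to $+\infty$, keeping the other $a_i$ fixed. The earlier rods do not move, and $\tau$ converges locally uniformly with its derivatives. The resulting field has $\Delta\ge\delta$. \qed

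\subsection{Failure of pointwise locality}

We prove Proposition \ref{propcrit}(ii). Let $u^0$ be the field with all $a_i=0$, and let $J$ be its set of rods in $I$. All $g_{ij}$ with $i\neq j$ exceed $1$, so rods are more than $1$ apart and $|J|\le L+1$. For $s\in[0,1]$, let $u^s$ have $a_i=0$ on $J$ and $a_i=s$ elsewhere. The algorithm makes the same first $|J|$ steps for $u^s$ as for $u^0$, and then leaves $I$. Thus $\mathcal F_Iu^s=\mathcal F_Iu^0$.

\medskip\noindent
{\em The field $u^s$ is nearly a translate of $u^0$.} Let $\tau^s$ be the tau function of $u^s(\cdot+s)$, which has $a_i=-s$ on $J$ and $a_i=0$ elsewhere. Fix $x\in I$, and choose a random set $r$ with probability $\tau_r^s/\tau^s$. Theorem \ref{theoloc} and the spacing of the rods give $\mathbb E|r|\le\p_x\log\tau^s\le CL$. With $f_r(z)=\re^{zx}B_r(z)$, Eq.~\eqref{add} gives
\[
\mathbb P(i\in r)=\re^{-2\chi_ia_i}\,\mathbb Ef_r(\chi_i)^2 .
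\]
Let $M_r=\max_{[1/2,1]}|f_r|$, and suppose that $M_r\ge\re^{-L}$. On the disc $|z-1|<1$ we have $|f_r|\le\re^{2L}$. In this disc slit along $[1/2,1]$, the harmonic measure of the circle at distance $d$ from the slit is $O(\sqrt d)$. By the two-constants theorem, $|f_r|\le CM_r$ within distance $L^{-2}$ of the slit, so $|f_r'|\le CL^2M_r$ on it. Thus $|f_r(\chi_i)|\ge M_r/2$ for at least $cN/L^2$ indices. In all cases, therefore, $M_r^2\le CL^2N^{-1}\sum_if_r(\chi_i)^2+\re^{-2L}$.

Taking expectations gives $\mathbb P(i\in r)\le CL^3/N$, so that $\mathbb P(r\cap J\ne\emptyset)\le CL^4/N\to0$. The terms $\tau^s_r$ with $r\cap J=\emptyset$ do not depend on $s$. Hence $\log\tau^s-\log\tau^0\to0$ uniformly on $I$. The third derivatives are bounded by Lemma \ref{lembound}, and interpolation gives
\begin{equation}\label{transl}
\sup_{x\in I}|u^s(x+s)-u^0(x)|\to0 .
\end{equation}

\medskip\noindent
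{\em The field $u^0$ is not locally constant.} For $x\in I$, sum the inequalities $h_i(x)\le0$ over the rods of $u^0$ to the right of $x$. As $\sum_ig_{ij}\le CN$, there are at least $cx$ rods in $[0,x]$. For small $\ep$, the interval $[\ep L,L/2-1]$ thus contains at least $cL/4$ rods. By Theorem \ref{theoloc}, it contains a point $x_*$ with $u^0(x_*)\ge c'$.

Suppose that $\sup_{[\ep L,L/2]}|u^s-\mathcal F_Iu^s|\to0$ for every $s\in[0,1]$. Then \eqref{transl} gives $u^0(x_*+s)-u^0(x_*)\to0$. By Lemma \ref{lembound}, along a subsequence $u^0(x_*+\cdot)$ converges in $C^\infty[0,1]$ to a constant $\gamma>0$. By \eqref{wron}, $D=2z/(w(z)-w(-z))$. So the coefficients of $D$ at infinity, evaluated at $x_*$, converge to those of $(1-\gamma/z^2)^{-1/2}$. The measures $\kappa$ in \eqref{kappa} then converge to the arcsine law on $[0,\gamma]$. This is impossible, because they give no mass to $(0,1/4)$. \qed

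\subsection{Every limit solves the kinetic equation}\label{sseclimit}

Take the setting of Theorem \ref{theohydro}. We show that, along a subsequence, $\rho^L_t$ converges for every $t$ to a weak solution with $|v|\le12$.

\medskip\noindent
{\em Step 1: compactness.} For $p=(x,t)$, set
\[
\mu^L_p=\frac1L\sum_i\big(K_i(Lp)-K_i(0,0)\big)\delta_{\chi_i},
\]
so that $\rho_t^L=\p_x\mu^L_{x,t}\,\dd x$. By \eqref{Kt} and Lemma \ref{lembound}, $\int\chi^{-1}\dd|\mu_p^L-\mu_q^L|\le C|p-q|$. Along a subsequence, $\mu^L_p$ therefore converges weakly for every $p$ to a measure $\mu_p$ on $(0,1]$, which is Lipschitz in $p$. The last term of \eqref{Kt} contributes to $\p_t\mu^L(\phi)$ a term $L^{-2}\p_x^2$ of a bounded function. Since $|12\chi_i^2-6u|\le12$, we obtain
\begin{equation}\label{speed}
|\p_t\mu(\phi)|\le12\,\p_x\mu(\phi)\qquad\text{for continuous }\phi\ge0 .
\end{equation}
Fix $p=(x,t)$ and $q=(x',t')$, and put
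\[
\sigma=\mu_p-\mu_q,\qquad H(z)=\Re\big[z(x-x')-4z^3(t-t')\big]-G\sigma(z).
\]
By \eqref{thou}, for non-real $z$ with $\Re z>0$,
\begin{equation}\label{Hlim}
\frac1L\log\Big|\frac{\psi(Lp,z)}{\psi(Lq,z)}\Big|\to H(z).
\end{equation}

\medskip\noindent
{\em Step 2: the limit is a flow.} For such $z$, Eq.~\eqref{lax} gives $\Im(z^2)\int_{-\infty}^x|\psi|^2=|\psi(x)|^2\Im w(x)$. As $w$ is bounded, at equal times and for $x'<x$ we have
\[
|\psi(x')|^2\le C_z\int_{x'-1}^{x'}|\psi|^2\le C_z'|\psi(x)|^2 .
\]
So $H\ge0$ off the real axis when $t=t'$ and $x'<x$. In this case $\sigma\ge0$, and Fatou's lemma extends the inequality to the real axis. That is, $\mu_{x,t}-\mu_{x',t}\in(x-x')\A$.

For each $t$, the weak derivative $\rho_{x,t}=\p_x\mu_{x,t}$ thus exists for almost every $x$ and lies in $\A$. We set it to $0$ elsewhere. By \eqref{speed} and the Radon--Nikodym theorem, $\p_t\mu=-v\rho$ with $v$ Borel and $|v|\le12$. Hence $(\rho,v)$ is a flow with potential $\mu$, and $\rho^L_t\to\rho_t$ for every $t$.

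\medskip\noindent
{\em Step 3: a sign rule.} We claim that, for all $p$ and $q$,
\begin{equation}\label{sign}
H(\chi)\,\sigma(\dd\chi)\ \text{ is a non-negative measure.}
\end{equation}
This is the central point of the derivation. By \eqref{res2}, the function
\[
F(z)=\psi(Lp,z)\psi(Lq,-z)-\sum_i\frac{\psi_i(Lp)\psi_i(Lq)}{z-\chi_i}
\]
is holomorphic in $\Re z>0$. By \eqref{D}, the subtracted sum is at most $1/|\Im z|$ in modulus. The first term equals $D(Lq,z)\psi(Lp,z)/\psi(Lq,z)$. So \eqref{Hlim} and Lemma \ref{lembound} show that $L^{-1}\log^+|F|\to H^+=\max\{H,0\}$ off the real axis.

To control $F$ near the real axis, view $\psi(Lq,-z)\,(\psi,\psi_x)(\cdot,z)$ as a solution of the linear system \eqref{lax}. The coefficients of this system are uniformly bounded for bounded $z$. At the point $Lq$ the solution equals $(D,z+D_x/2)$, which is $O(1/|\Im z|)$ on compact subsets of $\Re z>0$. By Gr\"onwall's lemma, on such a subset
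\[
L^{-1}\log^+|F|\le C(1+|p-q|)+\log^+(1/|\Im z|).
\]
The convergence to $H^+$ therefore holds in $L^1_{\rm loc}$. As $\log^+|F|$ is subharmonic, $\nabla^2H^+\ge0$ in distributions on $\Re z>0$. Exchanging $p$ and $q$ gives $\nabla^2H^-\ge0$, where $H^-=\max\{-H,0\}$.

By \eqref{pot}, $H$ is a difference of two locally bounded subharmonic functions on the half-plane, and $\nabla^2H=2\pi\sigma$. Hence $H\in W^{1,2}_{\rm loc}$. Its radial mollifications converge to it in $W^{1,2}_{\rm loc}$, and also locally boundedly at every point. For a smooth $\phi\ge0$ with compact support in the half-plane, this justifies the first equality in
\[
2\pi\int\phi H\,\dd\sigma=-\int\nabla(\phi H)\cdot\nabla H=-\sum_\pm\int\nabla(\phi H^\pm)\cdot\nabla H^\pm\ge0 .
\]
The second equality uses $\nabla H^\pm=\pm\1_{\pm H>0}\nabla H$. The inequality is $\nabla^2H^\pm\ge0$, tested on the non-negative $W^{1,2}$ function $\phi H^\pm$. This proves \eqref{sign}.

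\medskip\noindent
{\em Step 4: the equation of state.} Let $p$ be a point where the last statement of Lemma \ref{lempot} holds. For rational $c$, put
\[
\sigma_\ep=\ep^{-1}(\mu_{p+\ep(c,1)}-\mu_p),\qquad\sigma_0=(c-v)\rho_p .
\]
By \eqref{sign}, $\int\phi\,(c\chi-4\chi^3-G\sigma_\ep)\,\dd\sigma_\ep\ge0$ for continuous $\phi\ge0$. We may let $\ep\to0$. Indeed, $\int\phi\,G(\sigma_\ep-\sigma_0)\,\dd\sigma_\ep\to0$ by (E1), and $\int\phi\,G\sigma_0\,\dd\sigma_\ep\to\int\phi\,G\sigma_0\,\dd\sigma_0$ by (E2) applied to $\phi\sigma_\ep$. Thus, for $\rho_p$-almost every $\chi$ and all rational $c$,
\[
(c-v)\big[c(\chi-G\rho_p)-(4\chi^3-G\jmath_p)\big]\ge0 .
\]
Letting $c$ tend to $v$ from each side gives
\begin{equation}\label{eos2}
v\,(\chi-G\rho_p)=4\chi^3-G\jmath_p,
\end{equation}
which is \eqref{eos}. \qed

\subsection{Uniqueness of weak solutions}\label{ssecuniq}

Let $(\rho,v)$ be a weak solution with $|v|\le V$ and potential $\mu$. Define
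\[
h_p(\chi)=\chi x-4\chi^3t-G\mu_p(\chi),\qquad p=(x,t).
\]
By \eqref{pot}, $h$ is Lipschitz in $p$ uniformly in $\chi\in(0,1]$, and is non-decreasing in $x$. Eq.~\eqref{eos2} says formally that $(\p_t+v\p_x)h=0$. We first turn this into a conservation law.

\begin{lemma}\label{lemrenorm}
Let $\beta(\chi,s)\ge0$ be bounded, Borel in $\chi$ and smooth in $s$, with each $s$-derivative bounded. There is a Lipschitz function $M^\beta$ on $\R^2$ with gradient $\big(\int\beta(\chi,h)\dd\rho,-\int\beta(\chi,h)\dd\jmath\big)$. It satisfies $M^\beta(x,t)\le M^\beta(x',t')$ whenever $x'-x\ge V|t'-t|$. For every $t$,
\begin{equation}\label{trace}
M^\beta(x',t)-M^\beta(x,t)=\int_x^{x'}\!\!\int\beta(\chi,h_{s,t}(\chi))\,\rho_{s,t}(\dd\chi)\,\dd s .
\end{equation}
\end{lemma}
\begin{proof}
Let a superscript $\ep$ denote mollification in $p$. The continuity equation holds for test functions $\phi(\chi)\zeta(p)$, with $\phi$ bounded Borel and $\zeta\in C_c^\infty(\R^2)$. By Fourier expansion in $p$, it also holds for $\zeta(p)\beta(\chi,h^\ep_p(\chi))$. By \eqref{eos2}, almost everywhere for $\rho$,
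\[
(\p_t+v\p_x)h^\ep=G(\jmath^\ep-\jmath)-v\,G(\rho^\ep-\rho).
\]
By (E1), the term in which the derivative falls on $\beta$ is at most a constant times
\[
\int|\zeta(p)|\big(\|\jmath_p^\ep-\jmath_p\|+V\|\rho_p^\ep-\rho_p\|\big)\dd p .
\]
This tends to $0$, since $\rho$ and $\jmath$ are bounded measurable $\mathcal H$-valued functions. As $h^\ep\to h$ uniformly, the stated gradient is curl-free. This gives $M^\beta$, and its monotonicity follows from $|v|\le V$.

Eq.~\eqref{trace} holds for almost every $t$. Its right side is the limit, uniformly in $t$, of the Riemann sums $\sum_l\int\beta(\chi,h_{s_l,t})\,\dd(\mu_{s_{l+1},t}-\mu_{s_l,t})$. These are continuous in $t$ by \eqref{pot}. Hence \eqref{trace} holds for every $t$.
\end{proof}

Now let $(\tilde\rho,\tilde v)$ be a second weak solution with the same initial profile, and choose $V$ to bound both velocities. At time $0$ we have $\mu=\tilde\mu$ and $h=\tilde h$. Fix $p=(x,t)$, $\delta>0$ and a Borel set $A\subseteq\{\chi:h_p(\chi)-\tilde h_p(\chi)>\delta\}$. Take a smooth $b:\R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[\delta,\infty)$. Set
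\[
\beta(\chi,s)=\1_A(\chi)\,b(s-\tilde h_p(\chi)),\quad\beta'=\1_A-\beta,\quad q_\pm=(x\pm V|t|,0),\quad p_\pm=(x\pm2V|t|,t).
\]
On the segment $[p,p_+]$ we have $h\ge h_p$, so $\beta(\chi,h)=0$. Thus $M^\beta(p)=M^\beta(p_+)\ge M^\beta(q_+)$. Likewise $\beta'(\chi,\tilde h)=0$ on $[p_-,p]$, so $\tilde M^{\beta'}(p)=\tilde M^{\beta'}(p_-)\le\tilde M^{\beta'}(q_-)$. Up to constants, $\mu(A)=M^\beta+M^{\beta'}$ and $\tilde\mu(A)=\tilde M^\beta+\tilde M^{\beta'}$. Monotonicity then gives
\begin{align*}
\mu_p(A)-\mu_{q_-}(A)&\ge M^\beta(p)-M^\beta(q_-)\ge M^\beta(q_+)-M^\beta(q_-),\\
\tilde\mu_{q_+}(A)-\tilde\mu_p(A)&\ge\tilde M^{\beta'}(q_+)-\tilde M^{\beta'}(p)\ge\tilde M^{\beta'}(q_+)-\tilde M^{\beta'}(q_-).
\end{align*}
By \eqref{trace} at time $0$, the right sides add up to $\mu_{q_+}(A)-\mu_{q_-}(A)$. Hence $\mu_p(A)\ge\tilde\mu_p(A)$.

So $\mu_p-\tilde\mu_p$ is non-negative on $\{h_p>\tilde h_p\}$. By symmetry it is non-positive on $\{h_p<\tilde h_p\}$. Therefore
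\[
0\le\int(h_p-\tilde h_p)\,\dd(\mu_p-\tilde\mu_p)=-\|\mu_p-\tilde\mu_p\|^2 .
\]
By \eqref{energy}, $\mu=\tilde\mu$, and so $\rho_t=\tilde\rho_t$ for all $t$. \qed

\subsection{Proofs of the hydrodynamic theorems}

{\em Proof of Theorem \ref{theohydro}, except the converse in (i).} Section \ref{sseclimit} gives the compactness in (i). If $\rho_0^L\to\rho_0$, every subsequential limit is a weak solution starting from $\rho_0$. By Section \ref{ssecuniq}, the whole sequence converges. Eq.~\eqref{PK} gives \eqref{hydro} for step functions $f$, and the uniform bound on $\mathtt P_k[u]$ extends it to $L^1$.

For (iii), combine \eqref{loc} and \eqref{PK}. They show that the difference of the two measures tends to $0$ on $\chi^{2k+1}f(x)$, for $f\in C_c^1(\R)$. The case $k=0$ shows that both measures, multiplied by $\chi$, are locally uniformly bounded in $x$. If $\phi\in C_c((0,1])$, then $\phi(\chi)/\chi$ is a uniform limit of polynomials in $\chi^2$. The claim follows. \qed

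\medskip\noindent
{\em Proof of Proposition \ref{proprand}.} Two solutions of \eqref{fixed} satisfy $(\theta-\theta')(Y-Y')\ge0$. Multiplying by $\chi$ and integrating against $\nu$ gives $-\|\mu-\mu'\|^2\ge0$. So there is at most one $\mu$.

Almost surely, $L^{-1}\sum_i\delta_{(\chi_i,y_i/L)}\to\nu$ against bounded continuous functions. Let $T_{ij}=\1_{|\chi_i-\chi_j|<\delta}\log(2/|\chi_i-\chi_j|)$. Given $\chi_i$, these variables are independent for $j\ne i$, and $\mathbb E\,\re^{T_{ij}/2}\le1+C_\nu\sqrt\delta$. By the Chernoff bound and the Borel--Cantelli lemma, almost surely
\[
\lim_{\delta\to0}\limsup_{N\to\infty}\max_i\frac1L\sum_{j\ne i}T_{ij}=0 .
\]
This implies $\log(2/\Delta)=o(L)$. It also controls the singularity of $g$: whenever $L^{-1}\sum_{j\in r}\delta_{\chi_j}\to\lambda$ weakly for a sequence of sets $r$, we have $L^{-1}\sum_{j\in r}g_{ij}=G\lambda(\chi_i)+o(1)$ uniformly in $i$.

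Take $r=\{i:x_i(Lt)\le Lx\}$. Along a subsequence, $L^{-1}\sum_{i\in r}\delta_{(\chi_i,y_i/L)}$ converges to some $\theta\nu$ with $0\le\theta\le1$. Let $\mu$ be its spectral marginal. The function $Y$ of \eqref{fixed} is continuous on $(0,1]$, and at time $Lt$,
\[
h_i(Lx)/L=\chi_i\big(Y(\chi_i)-y_i/L\big)+o(1)
\]
uniformly in $i$. By Lemma \ref{lemover}, $\theta\nu$ is carried by $\{y\le Y(\chi)\}$ and $(1-\theta)\nu$ by $\{y\ge Y(\chi)\}$. This is \eqref{fixed}, and uniqueness gives convergence of the whole sequence. Hence $\rho^{L,\rm emp}_0$ converges, and so does $\rho_0^L$ by Theorem \ref{theohydro}(iii). \qed

\medskip\noindent
{\em Proof of the converse in Theorem \ref{theohydro}(i), and of Theorem \ref{theowp}.} First take a non-zero profile, compactly supported in $x$, whose spectral marginal $\bar\nu$ has a bounded density. Put
\[
\mu_x=\int_{-\infty}^x\rho_s\,\dd s,\qquad Y_x(\chi)=x+\frac1\chi G\big(\tfrac12\bar\nu-\mu_x\big)(\chi).
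\]
As $\rho_s\in\A$, the function $Y_x$ is non-decreasing in $x$. Let $\nu$ be the image of the profile under $(\chi,s)\mapsto(\chi,Y_s(\chi))$. The image of the part $s\le x$ is a measure $\theta\nu$ that solves \eqref{fixed} at $t=0$, with $\mu=\mu_x$. By Proposition \ref{proprand}, the profile is attained.

For a general profile, restrict $x$ to $[-1/\ep,1/\ep]$ and replace each $\lambda=\rho_x$ by $\ep^{-1}\int_{1-\ep}^1s\lambda^{(s)}\dd s$, where $\lambda^{(s)}$ is the image of $\lambda$ under $\chi\mapsto s\chi$. The result lies in $\A$, because $G\lambda^{(s)}(\chi)=G\lambda(\chi/s)$. Its density is at most $\ep^{-1}\int\chi^{-1}\dd\lambda\le1/(2\ep)$. These profiles converge to the given one as $\ep\to0$, so a diagonal sequence attains it with $\E=o(L)$. The zero profile is attained by a single soliton.

Applying Section \ref{sseclimit} to this sequence gives a weak solution with $|v|\le12$ and the required initial profile. Uniqueness was proved in Section \ref{ssecuniq}. \qed

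\section{Conclusion}\label{secconc}

The KdV rods carry the conserved charges of every multi-soliton field, and at the Euler scale their density evolves by El's equation. The derivation does not use localisation of the bound states. It rests on the sign rule \eqref{sign}, which follows from the summability of the residues \eqref{res2} and is equally valid in a condensate.

Three questions remain open. Theorem \ref{theohydro} gives no rate of convergence, and so says nothing about fluctuations or diffusive corrections. It does not cover radiation or unbounded amplitudes. Finally, \cite[Thm 2.4]{D} shows that, away from condensation, the projection $\mathcal F_I$ also preserves cell averages of observables that are not conserved. Proposition \ref{propcrit}(ii) rules out a pointwise proof of this at all densities, but does not decide the averaged statement.

\end{document}
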